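\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bka}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\title{Infinite soliton trains with localized data\\ for gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

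\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the two-dimensional gravity water wave equations in finite depth that converge at large time to a sum of infinitely many solitary waves. They are smooth, global forward in time and arbitrarily small. Their initial data decay like $|x|^{-2}$ up to a logarithm, the rate beyond which the Korteweg--de Vries equation has only finitely many solitons. Resolution into finitely many solitary waves and decaying radiation therefore fails for small localized data. The waves are added one at a time by a Nash--Moser iteration from $t=+\infty$. The main estimate is a bound on a right inverse of the linearized equation which is polynomial in the inverse amplitude of the new wave.

\smallskip
\noindent{\it Keywords:}\quad water waves, soliton train, solitary wave, soliton resolution.

\smallskip
\noindent{\it 2020 Mathematics Subject Classification:} 76B25 (35Q35, 35C08, 35B40).
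\end{abstract}

\section{Introduction}\label{sec1}

We consider the gravity water wave equations
\begin{equation}\label{ww}\tag{\textsc{ww}}
\p_tU=F(U),\qquad U=\begin{pmatrix}\eta\\ v\end{pmatrix},\qquad
F(U)=-\p_x\begin{pmatrix}\G(\eta)v\\ \eta+\frac12v^2-\frac12(1+\eta_x^2)B^2\end{pmatrix}.
\end{equation}
They govern an irrotational ideal fluid in $\{x\in\R,\ -1<y<\eta(t,x)\}$, with unit gravity and no surface tension. Here $v$ is the $x$-derivative of the trace of the velocity potential, and $\G(\eta)v=\Psi(x,\eta(x))$, where the stream function $\Psi$ solves
\[
\Delta\Psi=0,\qquad \Psi|_{y=-1}=0,\qquad (\Psi_y-\eta_x\Psi_x)|_{y=\eta}=v .
\]
The vertical and horizontal velocities at the surface are
\[
B=\frac{\eta_xv-\p_x\G(\eta)v}{1+\eta_x^2},\qquad V=v-\eta_xB .
\]
This is the Zakharov--Craig--Sulem system, with Dirichlet--Neumann operator $G(\eta)=-\p_x\G(\eta)\p_x$.

The question we address is whether a small, smooth and localized disturbance can produce infinitely many solitary waves. We show that it can.

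Let us recall what is known. Solitary waves of \eqref{ww} were constructed by Friedrichs and Hyers \cite{FH}, Beale \cite{Be}, and Amick and Toland \cite{AT}. Pego and Sun \cite{PS} proved that the small ones are linearly stable in exponentially weighted spaces. In infinite depth, small localized solutions are global and decay \cite{AD,IP}. In finite depth, a cubic lifespan bound was obtained in \cite{HIT}.

Solutions that converge to a finite sum of solitary waves are known for many semilinear equations, see for instance Martel \cite{Ma}. The closest earlier work is that of Ming, Rousset and Tzvetkov \cite{MRT}, who built them for water waves with strong surface tension. Their proof rests on the coercivity of the linearized energy. They observe that this fails for \eqref{ww}, and leave the case of zero surface tension open. Audiard \cite{Au} treated the quasilinear Euler--Korteweg system.

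Infinite trains have been constructed for the Korteweg--de Vries (KdV) equation by Martel and Merle \cite{MM}, and for nonlinear Schr\"odinger equations with large relative speeds by Le Coz, Li and Tsai \cite{LLT} and Le Coz and Tsai \cite{LT}. We know of none for water waves, with or without surface tension. For \eqref{ww} the speeds in a train of finite energy accumulate at $1$. The interactions then decay arbitrarily slowly, while the energy estimates for this quasilinear system grow at a fixed exponential rate.

We now describe the profile. For small $\e>0$, let $Q_\e=(\eta_\e,v_\e)$ be the even solitary wave with speed $c_\e=(1-\e^2)^{-1/2}$. Its elevation is close to $\e^2\operatorname{sech}^2(\sqrt3\e x/2)$, and by \cite[Section 5]{PS},
\begin{equation}\label{decay}
|\p_x^kQ_\e(x)|\le C_k\e^2e^{-\e|x|}\qquad\text{for }\e\le\e(k).
\end{equation}
For a fixed small $\e$ the wave is smooth with bounded derivatives. By interpolation with the slightly faster decay given in \cite{PS}, \eqref{decay} then holds for all $k$, with a constant depending on $\e$. Given a sequence $\e_1>\e_2>\cdots$, we set
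\begin{equation}\label{profile}
c_j=c_{\e_j},\qquad L_j=\e_j^{-1}(\log\e_j)^2,\qquad Q_j(t,x)=Q_{\e_j}(x-c_jt+L_j),
\end{equation}
and $W_n=\sum_{j\le n}Q_j$, $W_\infty=\sum_{j\ge1}Q_j$. Thus each wave starts at a distance from the origin which exceeds its own width only by a logarithmic factor.

\subsection{Infinite soliton trains}

\begin{theorem}[Infinite train of solitary waves]\label{th1}
Let $s\in\N$. There exist $\e_1^*>0$ and thresholds $\e_{n+1}^*=\e_{n+1}^*(\e_1,\dots,\e_n)\in(0,\e_n/2)$ with the following property. If $0<\e_n\le\e_n^*$ for all $n$, then \eqref{ww} has a solution $U\in C^\infty([0,\infty);H^\infty(\R))$ such that
\[
\sup_{t\ge0}\norm{\bka x^s(U-W_\infty)(t)}_{H^s}\le\e_1^2 .
\]
Moreover, for every $k\in\N$, the quantity $\norm{\bka x^k(U-W_\infty)(t)}_{H^k}$ is bounded and tends to $0$ as $t\to\infty$.
\end{theorem}

\begin{remark}[Choice of the parameters]
The amplitudes must decrease rapidly, and our thresholds are not explicit. The positions are explicit. Keeping them as close to the origin as in \eqref{profile} requires estimates that are quantitative as $\e\to0$, and this is the main point of the proof.
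\end{remark}

\subsection{Failure of finite soliton resolution}

\begin{theorem}[Small localized data with infinitely many solitary waves]\label{th2}
Let $s\in\N$, $0\le\alpha<3/2$ and $\delta>0$. There is a smooth solution $U=(\eta,v)$ of \eqref{ww} on $[0,\infty)$ with
\[
\norm{\bka x^\alpha U(0)}_{H^s}+\sup_{t\ge0}\norm{U(t)}_{H^s}\le\delta,\qquad
|U(0,x)|\lec\frac{\log^4(2+|x|)}{\bka x^2},
\]
and with the following property. For any finitely many profiles $\phi_1,\dots,\phi_N\in C_0(\R)$ and any functions $y_1(t),\dots,y_N(t)$,
\[
\liminf_{t\to\infty}\Big\|\eta(t)-\sum_{i=1}^N\phi_i(\cdot-y_i(t))\Big\|_{L^\infty}>0 .
\]
\end{theorem}

\begin{remark}[Comparison with KdV]
For KdV, the long-wave model of \eqref{ww}, data with $\int\bka x|u_0|\,dx<\infty$ carry finitely many solitons \cite{DT}. This covers $\bka x^\alpha u_0\in L^2$ with $\alpha>3/2$, and pointwise decay $|x|^{-\beta}$ with $\beta>2$. Theorem \ref{th2} reaches both exponents from the other side. We do not prove a converse for \eqref{ww}.
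\end{remark}

\begin{remark}[On the method]
We add to a train a new wave with parameter $\e\ll1$. Its interaction with the train decays at a rate of order $\e$, whereas the linearized flow around it grows at a rate $O(\e^{3/2})$. So this wave needs no stability theory, as in the high-speed constructions of \cite{CL,LLT,LT}. The older waves are too large for this argument. For them we deduce polynomial bounds from \cite{PS}, by splitting off a free wave as Mizumachi \cite{Mi} did for lattice solitons. These bounds lose derivatives, and we recover them with a separate energy estimate at high frequency.
\end{remark}

Section \ref{sec2} collects estimates on $F$ and on the linearized equation. Section \ref{sec3} shows how to add one wave to a train. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec4}.

\section{Estimates on the equation and its linearization}\label{sec2}

\subsection{The nonlinearity}

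\begin{lemma}\label{lem:F}
There exist $d_0\ge10$ and $\delta_0,a_0>0$ such that the following holds for $\norm U_{H^{d_0}}\le\delta_0$ and all integers $k\ge0$.
\begin{enumerate}
\item[(i)] The operator $\G(\eta)$ is symmetric and $\bka{\G(\eta)w,w}\simeq\norm w_{H^{-1/2}}^2$. Together with its derivatives in $\eta$, it maps $H^{k-1/2}$ to $H^{k+1/2}$ with tame bounds. Moreover,
\begin{equation}\label{symbol}
\norm{\p_x(\G(\eta)-\G(0))w}_{L^2}\lec\norm w_{H^{-1}} .
\end{equation}
\item[(ii)] Each map $\cN\in\{F,V,B\}$ is smooth, and $\norm{D^m\cN(U)[z_1,\dots,z_m]}_{H^k}$ is at most a constant times
\[
(1+\norm U_{H^{k+d_0}})\prod_i\norm{z_i}_{H^{d_0}}+\sum_i\norm{z_i}_{H^{k+d_0}}\prod_{l\ne i}\norm{z_l}_{H^{d_0}} .
\]
\item[(iii)] Let $\varphi_i$ be real functions with $\sum_i\norm{\varphi_i'}_{L^\infty}\le a_0$ and bounded higher derivatives. Then
\[
\norm{e^{\sum\varphi_i}D^m\cN(U)[z_1,\dots,z_m]}_{H^k}\le C(\norm U_{H^{k+d_0}})\prod_i\norm{e^{\varphi_i}z_i}_{H^{k+d_0}} .
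\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=\zeta+(1+\zeta)\eta(x)$ with $\zeta\in(-1,0)$. The problem for $\Psi$ becomes
\[
\iint \Pi\nabla\Psi\cdot\nabla\phi=\bka{v,\phi|_{\zeta=0}},\qquad
\Pi=\begin{pmatrix}1+\eta&-(1+\zeta)\eta_x\\-(1+\zeta)\eta_x&\frac{1+(1+\zeta)^2\eta_x^2}{1+\eta}\end{pmatrix},
\]
for all $\phi\in H^1$ vanishing at $\zeta=-1$. This form is symmetric and coercive. Differentiating in $x$ and using Moser's inequalities gives tame bounds for $\nabla\Psi$ in $L^2_\zeta H^k_x$, hence for the trace of $\Psi$ in $H^{k+1/2}$. The derivatives of $\Psi$ in $\eta$ solve the same problem, with sources that are products of derivatives of $\Pi$ and of lower-order derivatives of $\Psi$. This proves (ii), and (i) except for \eqref{symbol}.

Conjugation by $e^{\varphi(x)}$ changes the form by $O(\norm{\varphi'}_{L^\infty})$. It therefore stays coercive if $a_0$ is small, and the same induction on $k$ and $m$ gives (iii). One first takes bounded weights and then passes to the limit.

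Finally, the principal symbol of $G(\eta)$ is $|\xi|$, and $G(\eta)-|D|$ is bounded on $L^2$, uniformly on our ball if $d_0$ is large \cite[Section 3]{La}. This gives \eqref{symbol} for the high frequencies of $w$. The low frequencies are covered by the first part of (i).
\end{proof}

We use (iii) through the identity
\begin{equation}\label{cross}
\cN(Y+Z)-\cN(Y)-\cN(Z)=\int_0^1\!\!\int_0^1D^2\cN(\tau Y+\tau'Z)[Y,Z]\,d\tau\,d\tau'
\end{equation}
and its derivatives. With opposite exponential weights on $Y$ and $Z$, it shows that distant waves interact weakly.

\subsection{The linearized equation}

Set $\nu_k(U)=\sup_t\sum_{i\le2}\norm{\p_t^iU(t)}_{H^k}$. We call $U$ a \emph{background} if $\nu_{2d_0}(U)\le\delta_0$. It need not solve \eqref{ww}. Let
\[
\cL(U)=\p_t-DF(U),\qquad \cK(U)=\cL(U)-\cL(0)=-\int_0^1D^2F(\tau U)[U,\,\cdot\,]\,d\tau .
\]
The shape derivative formula $D\G(\eta)[h]v=Vh-\G(\eta)\p_x(Bh)$ gives, as in \cite[Section 4]{La},
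\begin{equation}\label{good}
\cL(U)=P^{-1}\cA P,\qquad \cA=\p_t+\p_xA,\qquad A=\begin{pmatrix}V&\G(\eta)\\ a&V\end{pmatrix}.
\end{equation}
Here $P(h,w)=(h,w-\p_x(Bh))$ and $a=1+\p_tB+V\p_xB$. We take $\delta_0$ so small that $\frac12\le a\le2$ and $|V|\le\frac12$. The natural spaces for $\cA$ are $X^k=H^k\times H^{k-1/2}$.

By Leibniz's rule, Lemma \ref{lem:F} and interpolation,
\begin{equation}\label{comm}
[\p_x^k,\p_xA]y=kV_x\p_x^ky+r_k,\qquad
\norm{r_k}_{X^0}\lec\norm y_{X^{k-1/2}}+\nu_{k+2d_0}(U)\norm y_{X^0}.
\end{equation}
Indeed, $[\p_x,\G(\eta)]=D\G(\eta)[\eta_x]$ has order $-1$. Every term of $r_k$ contains a derivative of the background, so we also have $\norm{r_k}_{X^0}\lec\nu_{k+2d_0}(U)\norm y_{X^k}$ when $\nu_{k+2d_0}(U)$ is bounded.

\begin{lemma}\label{lem:gron}
Let $U$ be a background and $\nu=\nu_{k+2d_0}(U)$. The equation $\cA y=0$ is well posed in $X^k$, and its solutions satisfy
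\[
\norm{y(t)}_{X^k}\le Ce^{C\nu|t-\tau|}\norm{y(\tau)}_{X^k}.
\]
The constant $C$ depends only on $k$ and on an upper bound for $\nu$.
\end{lemma}

\begin{proof}
For $y=(h,w)$, differentiate $\int ah^2+\bka{\G(\eta)w,w}$ in time. The off-diagonal terms cancel. All other terms are clearly $O(\nu\norm y_{X^0}^2)$, except $\int Vw\,\p_x\G(\eta)w$. Let $\Psi$ be the stream function associated with $w$. Let $Z$ be a vector field equal to $V(1,\eta_x)$ on the surface and to $0$ on the bottom, with $|\nabla Z|\lec\nu$. Since $Z$ is tangent to the surface, Rellich's identity gives
\[
\int Vw\,\p_x\G(\eta)w\,dx=\iint\Big(\sum_{i,l}\p_iZ_l\,\p_i\Psi\,\p_l\Psi-\tfrac12(\operatorname{div}Z)|\nabla\Psi|^2\Big)=O(\nu\norm w_{H^{-1/2}}^2).
\]
This is the case $k=0$, and \eqref{comm} gives the others. Existence follows by the usual vanishing viscosity argument.
\end{proof}

The flow $S_0(t)$ of $\cL(0)$ has the symbol
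\[
\begin{pmatrix}\cos t\omega&-i\Lambda\sin t\omega\\-i\Lambda^{-1}\sin t\omega&\cos t\omega\end{pmatrix},\qquad
\Lambda(\xi)=\Big(\frac{\tanh\xi}{\xi}\Big)^{1/2},\quad\omega(\xi)=\xi\Lambda(\xi).
\]
The function $\omega$ is holomorphic in a strip, where $\omega''$ is bounded, and $|\omega'|\le1$ on $\R$. Hence $|\operatorname{Im}\omega(\xi+ib)|\le|b|+Cb^2$ for $|b|\le a_0$, after decreasing $a_0$. Shifting the contour of integration gives
\begin{equation}\label{free}
\norm{e^{bx}S_0(t)z}_{H^k}\lec e^{(|b|+Cb^2)|t|}\norm{e^{bx}z}_{H^{k+1}} .
\end{equation}
It also shows that the kernel of $(1-\p_x^2)^{-1}S_0(t)$ is $O(e^{(|b|+Cb^2)|t|-|bx|})$.

\subsection{Polynomial growth around one solitary wave}

We use the following result of Pego and Sun \cite[Theorem 3.1]{PS}. Let $\e$ be small and $b=\e/2$. In the frame of the wave $Q_\e$, the equation $\cA y=0$ generates a $C^0$ semigroup on $e^{-bx}X^0$. This semigroup decays exponentially on a complement of the two-dimensional generalized kernel of its generator. In particular, its norm is $O(1+t)$. The result is stated in \cite{PS} for $(h,\p_x^{-1}w)$, which is equivalent because $\p_x$ is invertible in weighted spaces.

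The generator equals $(c_\e-V)\p_x$ plus an operator of order $1/2$ on the scale $X^k$. The domain of its $k$-th power is thus $e^{-bx}X^k$, and the same bound holds there. The symmetry $(t,x)\mapsto(-t,-x)$ gives the bound backward in time, with the opposite weight.

\begin{lemma}\label{lem:poly}
Fix a sufficiently small $\e_j$, and let $S_j(t,\tau)$ be the flow of $\cL(Q_j)$. There is an absolute constant $d$ such that, for all $k$ and $t\le\tau$,
\[
\norm{S_j(t,\tau)z}_{H^k}\le C(k,\e_j)\bka{\tau-t}^3\norm z_{H^{k+d}} .
\]
\end{lemma}

\begin{proof}
Write $S_j(t,\tau)z=z^0+z^1$ with $z^0=S_0(t-\tau)z$. Then $z^1(\tau)=0$, and
\[
\cL(Q_j)z^1=-\cK(Q_j)z^0,\qquad \cL(0)z^1=-\cK(Q_j)(z^0+z^1).
\]
Let $\mu=e^{-\e_j(x-c_jt+L_j)/2}$. Both $\mu Q_j$ and $\mu^{-1}Q_j$ are bounded in every $H^k$. By Lemma \ref{lem:F}(iii), the second equation and \eqref{free}, we have $\mu z^1\in H^\infty$ for smooth $z$.

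The source in the first equation is bounded in the norm weighted by $\mu$. The result of \cite{PS} therefore gives $\mu z^1=O(\bka{\tau-t}^2)$. Using the weights $\mu^{-1}$ and $\mu$ in Lemma \ref{lem:F}(iii), we find that the source in the second equation is $O(\bka{\tau-t}^2)$ without weight. Duhamel's formula for $S_0$ concludes the proof. Each step loses a fixed number of derivatives.
\end{proof}

\section{The perturbation argument}\label{sec3}

From now on $\e_{j+1}\le\e_j/2$, and $\e_1$ is so small that Lemma \ref{lem:poly} applies and $\sum_j\nu_{2d_0}(Q_j)<\delta_0/2$. We call a smooth solution $U_n$ of \eqref{ww} on $[0,\infty)$ an \emph{$n$-train} if $\nu_{2d_0}(U_n)<\delta_0/2$ and if, for some $\theta>0$, every derivative of $U_n-W_n$ is $O(e^{-\theta(t+|x|)})$.

\begin{proposition}[Adding one wave]\label{prop}
Let $U_n$ be an $n$-train and $s\in\N$. For every sufficiently small $\e=\e_{n+1}$ there is an $(n+1)$-train $U_{n+1}=U_n+Q_{n+1}+u$ such that
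\[
\norm{\bka x^su(t)}_{H^s}\le\e^2e^{-\kappa t/2},\qquad \kappa=\e^{5/4}.
\]
\end{proposition}

In this section we write $Q=Q_{n+1}$, $L=L_{n+1}$ and $U^0=U_n+Q$. Constants may depend on $U_n$ and on the Sobolev indices. They are uniform for $\e$ below a threshold that depends on these indices. For fixed $\e$ they are finite for all indices. The letter $\theta$ stands for positive rates that depend only on $U_n$. We use the norms
\[
|f|_k=\sup_{t\ge0}e^{\kappa t}\norm{f(t)}_{H^k},\qquad [f]_k=\sum_{i\le1}|\p_t^if|_k,\qquad \tn f_k=\sum_{i\le2}|\p_t^if|_k,
\]
and we define $|f|_{X^k}$ like $|f|_k$.

\subsection{The source term}

Fix $\sigma\in(1,c_n)$, and set $\mu=e^{-\e(x-\sigma t)/2}$ and $\gamma=\kappa^2$. For small $\e$, \eqref{decay} and the identity $\e L=(\log\e)^2$ give
\begin{equation}\label{sep}
\norm{\mu U_n}_{H^k}\lec1,\qquad \norm{e^{\gamma\bka x}\mu^{-1}Q}_{H^k}=O(\e^\infty e^{-2\kappa t}),
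\end{equation}
where $O(\e^\infty)$ means $O(\e^M)$ for every $M$. The same bounds hold for time derivatives. Let $R=\p_tU^0-F(U^0)$. By \eqref{cross} and Lemma \ref{lem:F}(iii),
\begin{equation}\label{R}
[e^{\gamma\bka x}R]_k=O(\e^\infty).
\end{equation}

The same argument applies to any $\cN$ among $V$, $a-1$, their first derivatives in $(t,x)$, and $\cK$. It gives
\begin{equation}\label{add}
\cN(U^0)-\sum_{j\le n+1}\cN(Q_j)=O(e^{-\theta t})+O(\e^\infty e^{-2\kappa t}).
\end{equation}
For $\cK$ this is meant in the norm of operators from $H^{k+d_0}$ to $H^k$. The first error comes from $U_n-W_n$ and from pairs of old waves. The second comes from the pair $(U_n,Q)$. Products of coefficients that belong to two different waves obey the same bound.

\subsection{An approximate inverse}

\begin{lemma}\label{lem:app}
For every $k$ there exist $d$, $M$ and a linear operator $\cT$ such that
\[
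|\cT f|_k\lec\e^{-M}|f|_d,\qquad |\cL(U^0)\cT f-f|_k\le O(\e^\infty)|f|_d .
\]
\end{lemma}

\begin{proof}
We do not keep track of losses of derivatives, since finitely many occur and their number does not depend on $\e$. For $j\le n+1$, let $S_j$ be the flow of $\cL(Q_j)$, and put
\[
\cS_jf(t)=-\int_t^\infty S_j(t,\tau)f(\tau)\,d\tau .
\]
If $f=O(e^{-\kappa't})$ with $\kappa'\ge\kappa$, then $\cS_jf=O(\kappa^{-4}e^{-\kappa't})$. For $j\le n$ this follows from Lemma \ref{lem:poly}. For $j=n+1$ it follows from Lemma \ref{lem:gron}, because $\nu_l(Q)\lec\e^{3/2}\ll\kappa$ for each fixed $l$.

Given such an $f$, we solve around each wave in turn, from the slowest to the fastest:
\[
z_{n+1}=\cS_{n+1}f,\qquad z_j=-\cS_j\cK(Q_j)\sum_{i>j}z_i\quad(j=n,\dots,1).
\]
Then $z=\sum_jz_j=O(\e^{-M}e^{-\kappa't})$, and
\begin{equation}\label{tri}
\cL(U^0)z-f=\sum_{i>j}\cK(Q_i)z_j+\Big(\cK(U^0)-\sum_i\cK(Q_i)\Big)z .
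\end{equation}

For $j\le n$, the function $z_j$ is small behind the wave $Q_j$. Indeed, it decays in time and solves
\[
\cL(0)z_j=-\cK(Q_j)\sum_{i\ge j}z_i .
\]
Fix $b\in(0,\e_n/2]$ with $b+Cb^2\le bc_n$, where $C$ is the constant in \eqref{free}. By \eqref{free}, the free flow is bounded backward in time for the weight $e^{-b(x-c_jt)}$. The source is localized by $Q_j$, so Duhamel's formula gives
\[
e^{-b(x-c_jt)}z_j=O(\e^{-M}e^{-\kappa't}).
\]
If $j<i\le n$, then $e^{b(x-c_jt)}Q_i=O(e^{-\theta t})$, and so $\cK(Q_i)z_j=O(\e^{-M}e^{-(\kappa'+\theta)t})$. Moreover $\mu\le1+e^{-b(x-c_jt)}$, so \eqref{sep} gives $\cK(Q)z_j=O(\e^\infty e^{-\kappa't})$.

By \eqref{add}, the right-hand side of \eqref{tri} is therefore $f_1+f_2$, where $f_1$ and $f_2$ are linear in $f$ and
\[
f_1=O(\e^{-M}e^{-(\kappa'+\theta)t}),\qquad f_2=O(\e^\infty e^{-\kappa't}).
\]
We keep $f_2$ as an error and repeat the construction with $-f_1$. After $m$ rounds, the part that is not $O(\e^\infty)$ decays like $e^{-m\theta t}$. Choose $m$ so that $m\theta$ exceeds the growth rate given by Lemma \ref{lem:gron} for $U^0$ in $X^{k+1}$. This choice does not depend on $\e$. That part is then removed exactly, by integrating the flow of $\cL(U^0)$ from $t=+\infty$.
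\end{proof}

\subsection{High frequencies}

Fix an even function $\beta\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-1,1]$, and set $\beta_\lambda=\beta(D/\lambda^3)$. The next lemma says that, once the low frequencies are damped, the linearized equation can be solved at the slow rate $\kappa$ with no loss of derivatives.

\begin{lemma}\label{lem:high}
Let $\cA$ be associated with $U=U^0+u$, where $\tn u_{2d_0}\le\kappa$. For each integer $k\ge0$ there are $C_k$ and $M_k$ such that, for $\lambda\ge C_k/\kappa$, the equation
\begin{equation}\label{damp}
\cA y-\lambda\beta_\lambda^2y=f
\end{equation}
has a solution, linear in $f$, with
\[
|y|_{X^k}\lec\e^{-M_k}\big(|f|_{X^k}+\tn u_{k+2d_0}|f|_{X^0}\big).
\]
It has at most one solution with $|y|_{X^1}<\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: an almost conserved energy.} Consider a solution $y=(h,w)$ of $(\cA+kV_x)y=0$. Put
\[
p=\sqrt a\,h,\qquad q=\Lambda(D)w,\qquad H=\p_x\Lambda(D),\qquad D_t=\p_t+V\p_x .
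\]
The operator $H$ is skew-adjoint and of order $1/2$. By \eqref{symbol} and the symbolic calculus,
\begin{align*}
D_tp+\big((k+1)V_x-\tfrac12D_t\log a\big)p+\sqrt a\,Hq&=O_{L^2}(\norm y_{X^{-1/2}}),\\
D_tq+(k+\tfrac12)V_xq+H(\sqrt a\,p)&=O_{L^2}(\norm y_{X^{-1/2}}).
\end{align*}
We write $\equiv$ for equality up to $O(\norm y_{X^0}\norm y_{X^{-1/2}})$. Let $m(t,x)>0$ be a smooth weight. The terms containing $H$ contribute $2\bka{\sqrt a\,p,[H,m]q}\equiv0$ to the derivative of $\int m(p^2+q^2)$. Hence
\begin{multline}\label{dE}
\frac d{dt}\int m(p^2+q^2)\equiv\int m\big(D_t\log m-(2k+1)V_x+D_t\log a\big)p^2\\
+\int m\big(D_t\log m-2kV_x\big)q^2 .
\end{multline}

Let $V_j$, $a_j$ and $D_j=(V_j-c_j)\p_x$ be the values of $V$, $a$ and $D_t$ for the single wave $Q_j$. Define
\[
m_j=(1-V_j/c_j)^{2k+1/2}a_j^{-1/2},\qquad r_j=\tfrac12m_j(\p_xV_j-D_j\log a_j).
\]
We have $D_j\log(1-V_j/c_j)=\p_xV_j$. So for the single wave, with $m=m_j$, the right-hand side of \eqref{dE} equals $\int r_j(q^2-p^2)$. For the background $U$ we take $m=\prod_{j\le n+1}m_j$ and $r=\sum_{j\le n+1}r_j$. By \eqref{add} and the bound on $u$, the right-hand side of \eqref{dE} is
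\[
\int r(q^2-p^2)+O(\varrho(t)\norm y_{X^0}^2),\qquad \varrho(t)=e^{-\theta t}+\kappa e^{-\kappa t}.
\]
Note that $\int_0^\infty\varrho\lec1$.

Now let $J=H^{-1}(1-\beta(D/N_0))$, where $N_0$ is a large constant. This operator has order $-1/2$. The two equations above give
\[
\frac d{dt}\bka{ra^{-1/2}p,Jq}\equiv-\bka{rHq,Jq}-\bka{ra^{-1/2}p,JH(\sqrt a\,p)}\equiv\int r(q^2-p^2).
\]
In the first step, the two transport terms combine into a commutator of order $-1/2$. For large $N_0$, the quadratic form
\[
\cE(y)=\int m(p^2+q^2)-\bka{ra^{-1/2}p,Jq}
\]
is equivalent to $\norm y_{X^0}^2$, and $\frac d{dt}\cE\equiv O(\varrho\,\cE)$.

\emph{Step 2: damping.} Suppose now that $(\cA+kV_x-\lambda\beta_\lambda^2)y=g$. The commutator of $\beta_\lambda$ with a smooth coefficient is $O(\lambda^{-3})$. The damping term therefore adds to $\frac d{dt}\cE$ at least
\[
c\lambda\norm{\beta_\lambda y}_{X^0}^2-C\lambda^{-2}\norm y_{X^0}^2 .
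\]
Also $\norm y_{X^{-1/2}}\lec\norm{\beta_\lambda y}_{X^0}+\lambda^{-3/2}\norm y_{X^0}$. By Young's inequality,
\[
-\frac d{dt}\cE\le C(\varrho+\lambda^{-1})\cE+C\cE^{1/2}\norm g_{X^0}.
\]
If $\lambda\ge C/\kappa$ with $C$ large, Gronwall's lemma gives
\begin{equation}\label{base}
|y|_{X^0}\lec\kappa^{-1}|g|_{X^0}.
\end{equation}
This holds for solutions on $[0,T]$ that vanish at $T$, uniformly in $T$. It also holds for solutions on $[0,\infty)$ with $|y|_{X^1}<\infty$, which proves uniqueness.

\emph{Step 3: derivatives.} Solve \eqref{damp} on $[0,T]$ with $y(T)=0$. Apply \eqref{base} to $y$, and then to $\p_x^ky$ with the help of \eqref{comm}. We obtain $|y|_{X^0}\lec\kappa^{-1}|f|_{X^0}$ and
\[
|y|_{X^k}\lec\kappa^{-1}\big(|f|_{X^k}+|y|_{X^{k-1/2}}+(1+\tn u_{k+2d_0})|y|_{X^0}\big).
\]
The term $|y|_{X^{k-1/2}}$ is absorbed by interpolation, at the cost of a power of $\kappa^{-1}$. We conclude by taking a weak limit as $T\to\infty$.
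\end{proof}

\subsection{An exact inverse}

\begin{lemma}\label{lem:inv}
There exist $d$ and $M$ such that, if $\tn u_d\le\e^M$, then $\cL(U^0+u)$ has a linear right inverse $\mathcal R(u)$ which satisfies, for every $k$,
\[
\tn{\mathcal R(u)f}_k\lec\e^{-M_k}\big([f]_{k+d}+\tn u_{k+d}[f]_d\big).
\]
\end{lemma}

\begin{proof}
Let $U=U^0+u$, and let $\cA$ and $P$ be as in \eqref{good}. Given $g$ with $|g|_{X^1}<\infty$, let $y_1$ solve \eqref{damp} with source $g$ and $\lambda=C_1/\kappa$. Then $\cA y_1=g+g_1$, where $g_1=\lambda\beta_\lambda^2y_1$ has frequencies $O(\lambda^3)$. Hence $|g_1|_l\lec\e^{-M_l}|g|_{X^1}$ for every $l$.

Take $\cT$ from Lemma \ref{lem:app} with $k=d_0+2$, and set $y_2=P\cT P^{-1}g_1$. Then
\[
g-\cA(y_1-y_2)=P\Big(\big(\cL(U^0)\cT-1\big)+\big(\cL(U)-\cL(U^0)\big)\cT\Big)P^{-1}g_1 .
\]
For $d$ large, the norm $|\cdot|_{X^1}$ of the right-hand side is at most
\[
\big(O(\e^\infty)+C\e^{-M'}\tn u_d\big)|g|_{X^1},
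\]
where $M'$ does not depend on $\e$. This is at most $\frac12|g|_{X^1}$ if $M>M'$ and $\e$ is small. A Neumann series now gives a solution of $\cA y=g$ with $|y|_{X^1}\lec\e^{-M_1}|g|_{X^1}$.

For $k\ge1$ and $\lambda=\max(C_1,C_k)/\kappa$, this same $y$ solves \eqref{damp} with source $g-\lambda\beta_\lambda^2y$. The second term of this source is smooth. By uniqueness and the estimate in Lemma \ref{lem:high},
\[
|y|_{X^k}\lec\e^{-M_k}\big(|g|_{X^k}+\tn u_{k+2d_0}|g|_{X^1}\big).
\]
We set $z=\mathcal R(u)f=P^{-1}y$, with $g=Pf$. The two time derivatives of $z$ are estimated from the equation $\p_tz=DF(U)z+f$ and Lemma \ref{lem:F}(ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

\emph{Step 1: existence.} We run the Nash--Moser scheme of \cite{SR}, keeping track of $\e$. Let
\[
\Phi(u)=\p_t(U^0+u)-F(U^0+u).
\]
Increase $d$ so that $d\ge s+4d_0$. By Lemma \ref{lem:F}(ii) and \eqref{R}, for $\tn u_{2d},\tn z_{2d}\le\e^M$ we have
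\[
[\Phi(u)]_k\lec1+\tn u_{k+d},\qquad [\Phi(u+z)-\Phi(u)-\Phi'(u)z]_d\lec\tn z_{2d}^2 .
\]
We also have $[\Phi'(u)z]_d\lec\tn z_{2d}$ for every $z$.

Set $N_0=\e^{-A}$ with $A$ large, and $N_{l+1}=N_l^{3/2}$. Starting from $u_0=0$, define
\[
z_l=-\mathcal R(u_l)\Phi(u_l),\qquad u_{l+1}=u_l+\beta(D/N_l)z_l .
\]
Write $e_l=[\Phi(u_l)]_d$ and $b_l(k)=1+\tn{u_l}_k$. As long as $\tn{u_l}_{2d}\le\e^M$ and $e_l\le1$, Lemma \ref{lem:inv} gives $\tn{z_l}_0\le Ke_l$ and $\tn{z_l}_{k-2d}\le K_kb_l(k)$ for $k\ge2d$. Here $K$ and $K_k$ denote quantities bounded by fixed powers of $\e^{-1}$. It follows that
\begin{gather*}
\tn{u_{l+1}-u_l}_{2d}\le KN_l^{2d}e_l,\qquad b_{l+1}(k)\le K_kN_l^{2d}b_l(k),\\
e_{l+1}\le K\big(N_l^{-21d}b_l(25d)+N_l^{4d}e_l^2\big).
\end{gather*}

Choose $A$ so that $K+K_{25d}\le N_0^{d/2}$ and $2N_0^{-7d}\le\e^M$. By \eqref{R}, $e_0\le N_0^{-10d}$ for small $\e$. By induction,
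\[
e_l\le N_l^{-10d},\qquad b_l(25d)\le N_l^{5d},\qquad \tn{u_{l+1}-u_l}_{2d}\le N_l^{-7d}.
\]
Hence $u_l$ converges to a solution of $\Phi(u)=0$ with $\tn u_{2d}\le2N_0^{-7d}\le\e^A$.

Now fix $\e$. For any $k$ we have $K_k\le N_l^{d/2}$ when $l$ is large, so $b_l(k)\le C(k,\e)N_l^{5d}$. Interpolating with the bound on $\tn{u_{l+1}-u_l}_{2d}$, we see that $u_l$ converges in every norm $\tn\cdot_k$.

\emph{Step 2: localization in space.} We have
\[
u(t)=-\int_t^\infty S_0(t-\tau)g(\tau)\,d\tau,\qquad g=-R+F(U^0+u)-F(U^0)-DF(0)u .
\]
Let $\rho=e^{\gamma\varphi}$, where $\varphi\le\bka x$ is a bounded smooth truncation of $\bka x$ with $|\varphi'|\le1$ and uniformly bounded higher derivatives. The kernel bound that follows \eqref{free}, with $b=2\gamma$, gives
\[
\norm{\rho S_0(t)g}_{H^s}\lec\gamma^{-1}e^{3\gamma|t|}\norm{\rho g}_{H^{s+2}} .
\]
Since $\gamma L\le1$, we have $\norm{\rho U^0(t)}_{H^k}\lec e^{2\gamma t}$. Put $l=d_0+2$. By Taylor's formula and Lemma \ref{lem:F}(iii),
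\[
\norm{\rho(g+R)}_{H^{s+2}}\lec e^{2\gamma t}\norm u_{H^{s+l}}+\norm{\rho^{1/2}u}_{H^{s+l}}^2 .
\]
Interpolation on unit intervals and the Cauchy--Schwarz inequality give
\begin{equation}\label{interp}
\norm{\rho^{1/2}u}_{H^{s+l}}^2\lec\norm{\rho u}_{H^s}\norm u_{H^{s+2l}} .
\end{equation}
Thus the finite quantity $Y=\sup_te^{\kappa t/2}\norm{\rho u(t)}_{H^s}$ satisfies
\[
Y\lec\gamma^{-1}\kappa^{-1}\e^A(1+Y).
\]
For $A$ large we get $Y\lec\kappa^{-3}\e^A$, uniformly in the truncation, so we may take $\rho=e^{\gamma\bka x}$. Since $\bka x^s\lec\gamma^{-s}\rho$, the estimate of the proposition holds if $A$ was chosen large enough in terms of $s$.

Finally, \eqref{interp} with arbitrary $l$ shows that all space derivatives of $u$ are $O(e^{-\kappa t/2-\gamma|x|/2})$. The equation and Lemma \ref{lem:F}(iii) give the same bound for time derivatives. Moreover $\nu_{2d_0}(Q+u)\to0$ as $\e\to0$. Hence $U_n+Q+u$ is an $(n+1)$-train.\qed

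\section{Construction of infinite soliton trains}\label{sec4}

\subsection{Proof of Theorem \ref{th1}}

The wave $U_1=Q_1$ is a $1$-train if $\e_1^*$ is small. Suppose that the $n$-train $U_n$ has been constructed. We apply Proposition \ref{prop} with $s+n$ in place of $s$, and let $\e_{n+1}^*<\e_n/2$ be the resulting threshold. We also require that $\e_n^*\le\e(k)$ for all $k\le s+n$, with $\e(k)$ as in \eqref{decay}. For $\e_{n+1}\le\e_{n+1}^*$ we obtain an $(n+1)$-train $U_{n+1}=U_n+Q_{n+1}+u_{n+1}$ with
\[
\norm{\bka x^{s+n}u_{n+1}(t)}_{H^{s+n}}\le\e_{n+1}^2e^{-\kappa_{n+1}t/2},\qquad \kappa_{n+1}=\e_{n+1}^{5/4}.
\]

Each $u_n$ decays exponentially in $(t,x)$, together with all its derivatives. Hence, for every $k$, the series $\sum_n\bka x^ku_n$ converges in $H^k$, uniformly in $t\ge0$, and its sum tends to $0$ as $t\to\infty$. By \eqref{decay}, the series $\sum_nQ_n$ also converges in every $H^k$, uniformly in $t$. Therefore $U_n$ converges to
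\[
U=W_\infty+\sum_{n\ge2}u_n
\]
in $C_b([0,\infty);H^k)$ for all $k$. By Lemma \ref{lem:F}, $U$ solves \eqref{ww}, and it is then smooth in time. The first estimate of the theorem follows from $\sum_{n\ge2}\e_n^2\le\e_1^2$.\qed

\subsection{Proof of Theorem \ref{th2}}

We may assume $s\ge2$. Let $U$ be given by Theorem \ref{th1}. By \eqref{decay},
\[
\norm{Q_n(t)}_{H^s}\lec\e_n^{3/2},\qquad \norm{\bka x^\alpha Q_n(0)}_{H^s}\lec\e_n^{3/2-\alpha}|\log\e_n|^{2\alpha}.
\]
Since $\alpha<3/2$ and $\e_{n+1}\le\e_n/2$, both sums over $n$ tend to $0$ with $\e_1$. This gives the smallness.

The function $(U-W_\infty)(0)$ belongs to the Schwartz class, and
\[
|W_\infty(0,x)|\lec\sum_n\e_n^2e^{-\e_n|x+L_n|}.
\]
Let $|x|\ge2$. There are boundedly many $n$ with $|x|/2<L_n<2|x|$, and for these $\e_n^2\lec|x|^{-2}\log^4|x|$. For the other $n$ we have $|x+L_n|\ge\frac12\max(|x|,L_n)$. The corresponding term is then at most
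\[
\e_n^2e^{-\e_n|x|/4}e^{-(\log\e_n)^2/4}\lec|x|^{-2}e^{-(\log\e_n)^2/4},
\]
which is summable in $n$. This proves the pointwise bound.

Finally, let $x_n(t)=c_nt-L_n$. The speeds are distinct, so $\eta(t,x_n(t))\to\eta_{\e_n}(0)>0$ for each $n$, by dominated convergence. The mutual distances of the points $x_1(t),\dots,x_{N+1}(t)$ tend to infinity. At each time one of these points is at least half their minimal distance away from all of $y_1(t),\dots,y_N(t)$. At that point $\sum_i\phi_i(\cdot-y_i(t))$ is $o(1)$ as $t\to\infty$. The lower limit in the theorem is thus at least $\min_{n\le N+1}\eta_{\e_n}(0)>0$.\qed

\end{document}
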